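\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{\bf{Remark}}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\real}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\db}{\bar\partial}
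\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Drift and iterated logarithms in the Hermitian-Yang-Mills flow]{Nilpotent drift and iterated logarithms in the Hermitian-Yang-Mills flow on non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the metric along the Hermitian-Yang-Mills flow up to a bounded factor, for every holomorphic vector bundle over every compact Hermitian surface, and in all dimensions when the graded sheaf is locally free. No K\"ahler, Gauduchon or astheno-K\"ahler condition is imposed. The metric is given by exponentials and powers of iterated logarithms, in a frame moved by a unipotent one-parameter group. This drift is present because the degree is not topological, and it changes the exponents. Consequently the law of Haiden, Katzarkov, Kontsevich and Pandit does not extend to non-K\"ahler manifolds, and we find the minimization problem that replaces it.
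\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a holomorphic vector bundle over a compact connected Hermitian manifold $(M,\omega)$ of dimension $n$, and write $\theta_H=\sqrt{-1}\Lambda_\omega F_H$ for the mean curvature of a metric $H$ on $E$. We study the Hermitian-Yang-Mills flow
\begin{equation}\label{flow}
H^{-1}\frac{\partial H}{\partial t}=-\theta_H .
\end{equation}
Its solutions exist for all time (\cite{Do85,Zh}). The customary normalization is recovered by passing to $e^{2\lambda t}H(2t)$.

For K\"ahler $\omega$, the connections of $H(t)$ subconverge modulo gauge to the double dual of the graded sheaf of the Harder-Narasimhan-Seshadri filtration (\cite{DW,Ja,Sib}). Chen, Li, Zhang and Zhang (\cite{CLZZ}), building on \cite{NZ}, extended this to metrics which are both Gauduchon and astheno-K\"ahler. For every Gauduchon metric they also showed that the eigenvalues of $\theta_{H(t)}$ converge in $L^2$ to the Harder-Narasimhan slopes. These results concern the exponential rates of $H(t)$. A finer problem is to find $H(t)$ itself up to a bounded factor.

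Haiden, Katzarkov, Kontsevich and Pandit (\cite{HKKP1,HKKP2}) solved this problem on Riemann surfaces. The answer involves powers of $t$, $\log t$, $\log\log t$, and so on, with exponents read off from the lattice of subbundles of a given slope. They anticipated a version in higher dimension, valid outside a set of codimension two. Lam (\cite{Lam}) proved it for semistable bundles on K\"ahler manifolds when the graded sheaf is locally free. Both works use the fact that the flow is the gradient flow of a convex functional. Here we treat arbitrary Hermitian metrics, for which such a functional is in general not available, and on surfaces we allow bubbling.

We first fix some notation. Let $\hat\omega$ be a Gauduchon metric conformal to $\omega$ (\cite{Ga}), and let $\nu$ be the probability measure proportional to $\omega\wedge\hat\omega^{n-1}$. The degree of a sheaf is the $\nu$-integral of the mean curvature of any metric on its determinant. This is a fixed positive multiple of the usual $\hat\omega$-degree. Choose a Harder-Narasimhan-Seshadri filtration $0=E_0\subset\dots\subset E_l=E$ (\cite{Br}), with stable torsion-free quotients $\mathcal Q_j$. Let $\Sigma$ be the set where some $\mathcal Q_j$ is not locally free. We shall assume that $n=2$ or $\Sigma=\emptyset$. Then $\Sigma$ is finite and
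\begin{equation}
G:=\bigoplus_{j=1}^l\mathcal Q_j^{**}=\bigoplus_iQ_i\otimes V_i ,
\end{equation}
where the $Q_i$ are pairwise non-isomorphic stable bundles and the $V_i$ are vector spaces. Let $m_i$ and $\mu_i$ be the rank and slope of $Q_i$. By \cite{Bu,LY} and a conformal change, $Q_i$ has a metric $K_i$ with $\theta_{K_i}=\mu_i$.

A \emph{monomial of depth $d$} is a product $t^{a_1}(\log t)^{a_2}(\log\log t)^{a_3}\cdots$ of $d$ factors with real exponents. A family of metrics on a vector space is \emph{monomial} if it is diagonal, with monomial entries, in a fixed basis. We write $h[g]$ for the metric $h(g\,\cdot,g\,\cdot)$, and $A\asymp B$ if $C^{-1}B\le A\le CB$ for all large $t$.

\begin{thm}\label{thmA}
Let $E$ be a holomorphic vector bundle over a compact Hermitian manifold $(M,\omega)$, and assume that $n=2$ or $\Sigma=\emptyset$. There are a smooth splitting $E\cong G$ over $M\setminus\Sigma$, nilpotent endomorphisms $N_i$ of $V_i$, and monomial metrics $D_i(t)$ on $V_i$ of depth at most $l-1$, such that every solution of \eqref{flow} satisfies
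\begin{equation}\label{main}
H(t)\asymp K(t):=\bigoplus_i e^{-\mu_it}\,K_i\otimes D_i(t)[e^{-tN_i}]
\end{equation}
uniformly on $\{\dist(\cdot,\Sigma)\ge t^{-1/2}\}$. On a fixed neighborhood of each $p\in\Sigma$, $H(t)$ is uniformly equivalent to the metric of an ADHM instanton on $\C^2$, whose holomorphic bundle is independent of $t$ and whose value at infinity is $K(t)|_p$.
\end{thm}

\begin{cor}\label{corB}
Under the same assumption, each eigenvalue of $H(0)^{-1}H(t)$ is equivalent to $e^{-\mu t}$ times a monomial, locally uniformly on $M\setminus\Sigma$. Here $\mu$ runs through the Harder-Narasimhan type of $E$, and the monomials depend neither on the point nor on $H(0)$.
\end{cor}

Next we identify the \emph{drift} $N=\bigoplus N_i$ and the exponents. Define
\begin{equation}
\zeta:H^1(M,\OO)\to\C,\qquad \zeta[\eta]=\int_M\sqrt{-1}\Lambda_\omega\partial\eta\,d\nu .
\end{equation}
The line bundle given by $\db+\eta$ has degree $2\real\zeta[\eta]$. So $\zeta=0$ exactly when the degree vanishes on $\Pic^0(M)$. This holds if $\omega$ is balanced. On a surface it holds if and only if $b_1$ is even (\cite[Section 1.3]{LT}), that is, if and only if $M$ admits a K\"ahler metric (\cite{Bu2}).

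The stable factors are glued inside $E$ by extension classes, and by ADHM matrices at the points of $\Sigma$. Proposition \ref{normal} records these as finitely many linear maps, called arrows, between the spaces $V_i$ and auxiliary spaces $W_p$, $p\in\Sigma$. The arrows from $V_i$ to itself are the coefficients of a class $a_{ii}\in H^1(M,\End Q_i)\otimes\End V_i$. Let $\fa_j$ be the span of all products of at least $j$ arrows that lead from some $V_i$ to some $V_{i'}$ with $\mu_i=\mu_{i'}$. For an increasing $\mathbb R$-filtration $F$ of each $V_i$, put
\begin{equation}
\|F\|^2=\sum_i m_i\sum_\lambda\lambda^2\dim \mathrm{gr}^F_\lambda V_i .
\end{equation}

\begin{thm}\label{thmC}
In Theorem \ref{thmA} one can take $N_i=m_i^{-1}\big((\zeta\circ\tr)\otimes\mathrm{Id}\big)(a_{ii})$. The filtration $F_\lambda=\{v:|v|^2_{D(t)}\le t^{\lambda+o(1)}\}$ defined by $D=\bigoplus D_i$ is then the unique filtration of least norm satisfying
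\begin{equation}\label{gap}
\ad_N^k(w)\,F_\lambda\subset F_{\lambda-j-2k}\qquad\text{for all }w\in\fa_j,\ j\ge1,\ k\ge0 .
\end{equation}
\end{thm}

The exponents of $\log t$, $\log\log t,\dots$ come from the same minimization for smaller quivers, which are constructed in Section 3. If $\Sigma=\emptyset$ and $N=0$, then \eqref{gap} only asks that each slope-preserving arrow lower the weight by at least one. This is the condition in \cite{HKKP1}. The further conditions imposed by $N$ do change the answer.

\begin{thm}\label{thmD}
$(1)$ If $\zeta\neq0$, in particular on every non-K\"ahler surface, there is an extension of $\OO$ by $\OO$ with the following properties. The eigenvalues of $H(0)^{-1}H(t)$ are equivalent to $t^{\pm3/2}$, $\sup_M|\theta_{H(t)}|\ge ct^{-1/2}$ for large $t$, and at no point is $H(t)$ equivalent to a metric diagonal in a fixed basis.

$(2)$ Let $M$ be the blow-up of a non-K\"ahler surface at a point, with any Hermitian metric. There is a semistable bundle of rank $3$ and degree $0$ whose saturated subsheaves of degree $0$ form a chain of subbundles $0\subset E_1\subset E_2\subset E$, and for which the quotient metric on $E/E_2$ grows like $t^{3/2+o(1)}$.
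\end{thm}

For these two lattices the weight filtration of \cite{HKKP1} gives $t^{\pm1/2}$ and $t$, respectively. By part (1) and Theorem \ref{thmC}, a compact complex surface is K\"ahler if and only if the drift can be omitted from \eqref{main} for all bundles.

\begin{rem}
We do not treat the case $n\ge3$, $\Sigma\ne\emptyset$. The argument uses the ADHM construction as an exact model of the bubbles, and we have no substitute for it in higher dimension.
\end{rem}

The outline of the proof follows \cite{HKKP1,HKKP2}: one reduces to a flow of metrics on a quiver representation, rescales by a filtration of least norm, passes to the time $\log t$, and repeats. The main difference is that our reduced flow contains a term linear in the extension classes. This term is of order $t^{-1/2}$, larger than the quadratic term of order $t^{-1}$, and it is not a gradient. Moreover the spaces $W_p$ carry no time derivative. We introduce a class of non-variational flows which has both features and is preserved by rescaling. Our Lemma \ref{stable} replaces King's theorem (\cite{Ki}) for this class, and its proof is modelled on \cite{UY}. Viewing ADHM data as complexes built from $\OO$ and $\OO_p[-1]$ is a known device, see \cite{BFG}. The effect of a non-topological degree on instanton moduli spaces near reducible points was studied by Teleman (\cite{Te}).

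The sections are arranged in the following way. Section 2 contains a comparison lemma, estimates for instantons and the construction of the arrows. In Section 3 we solve the finite-dimensional problem. In Section 4 we prove Theorem \ref{thmA}, Corollary \ref{corB} and Theorem \ref{thmC}. Section 5 gives the applications, including Theorem \ref{thmD}.

\section{Preliminary results}

\subsection{The linearized operator and a comparison lemma}
Let $P=\sqrt{-1}\Lambda_\omega\db\partial$. By the choice of $\nu$ we have $\int Pu\,d\nu=0$ for every function $u$.

\begin{lem}\label{compare}
Let $H(t)$ solve \eqref{flow}, and let $\tilde H(t)$, $t\ge t_0$, be a smooth family of metrics with
\begin{equation}\label{integrable}
\int_{t_0}^\infty\!\int_M|\tilde H^{-1}\partial_t\tilde H+\theta_{\tilde H}|_{\tilde H}\,d\nu\,dt<\infty .
\end{equation}
Assume that $|\theta_{\tilde H}|_{\tilde H}$ is uniformly bounded, or that $n=2$ and
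\begin{equation}\label{kato}
\sup_{y,t}\int_M|\theta_{\tilde H}|_{\tilde H}\dist(y,\cdot)^{-2}d\nu<\infty .
\end{equation}
Then $H(t)\asymp\tilde H(t)$ uniformly on $M$.
\end{lem}

\begin{proof}
For $k=\tilde H^{-1}H$ one has the pointwise inequality $P\log\tr k\le\tr(k(\theta_H-\theta_{\tilde H}))/\tr k$, see \cite[Lemma 3.1]{Si} and \cite{Zh}. Apply it on $E\oplus E^*$. The positive function $u=\log(\tr k+\tr k^{-1})$ then satisfies
\[
(\partial_t+P)u\le|\tilde H^{-1}\partial_t\tilde H+\theta_{\tilde H}|_{\tilde H},\qquad Pu\le|\theta_H|_H+|\theta_{\tilde H}|_{\tilde H}.
\]
The first inequality bounds $\int u\,d\nu$. By the maximum principle $\sup_M|\theta_H|_H$ is nonincreasing. Green's formula and the second inequality now bound $\sup_Mu$.
\end{proof}

At each $p\in\Sigma$ fix centered coordinates $z$ with $\omega(p)=\sqrt{-1}\sum dz_k\wedge d\bar z_k$, and holomorphic frames of the $Q_i$ which are unitary at $p$. Thus $G=\OO\otimes U_p$ near $p$, where $U_p$ is the fiber. Let $r>0$ be a smooth function on $M\setminus\Sigma$ equal to $|z|$ near $\Sigma$, with $r=1$ if $\Sigma=\emptyset$. We write $u=O_*(f)$ if $|\nabla^ku|\le C_kfr^{-k}$ for all $k\geq0$.

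A metric $h=\bigoplus h_i$ on $V_+=\bigoplus V_i$ gives the metric $K_h=\bigoplus K_i\otimes h_i$ on $G$. Its Chern connection $\partial+\db$ and its mean curvature $\theta_0=\bigoplus\mu_i$ are independent of $h$. Every $\End G$-valued form is a finite sum of terms $\varphi\otimes w$, with linearly independent $\Hom(Q_i,Q_{i'})$-valued forms $\varphi$ and with $w\in\Hom(V_i,V_{i'})$. We call the $w$ its \emph{coefficients}. Since $|\varphi\otimes w|_{K_h}=|\varphi||w|_h$, estimates for operators acting only on $\varphi$ are uniform in $h$. This will be used throughout.

Let $\End^0G$ be the sum of the blocks with $\mu_i=\mu_{i'}$, and put $L\gamma=\sqrt{-1}\Lambda_\omega\partial\gamma$ for $(0,1)$-forms $\gamma$. On $\End^0G$ we have $P=-L\db$, and $P$ commutes with taking adjoints. The Bochner formula shows that $\ker P$ consists of parallel sections. By stability, $\ker P=\fg:=\bigoplus\End V_i$. Define the projection $\Pi$ onto $\fg$ by
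\[
\int_M\tr(\phi\,\Pi u)\,d\nu=\int_M\tr(\phi u)\,d\nu\qquad(\phi\in\fg).
\]
Since $\Pi P=0$ and $P$ has index zero, there is a Green operator $\GG$ with $P\GG=1-\Pi$ and $\Pi\GG=0$. When $n=2$, the standard estimates for its kernel give
\begin{equation}\label{green}
\begin{aligned}
&\GG f=O_*(r^{-1})\quad\text{if }f=O_*(r^{-3}),\\
&\GG(c_pY\delta_p)=r^{-2}Y+O_*(|Y|r^{-1})\quad\text{near }p .
\end{aligned}
\end{equation}
Here $Y\in\End^0G|_p$, $\delta_p$ is the Dirac mass relative to $\nu$, and $c_p>0$ is a constant.

\subsection{ADHM instantons}
Let $U,W$ be vector spaces. A quadruple $x=(B_1,B_2,I,J)$, with $B_k\in\End W$, $I:U\to W$ and $J:W\to U$, defines a sequence $d_x$ of maps over $\C^2$:
\[
W\xrightarrow{\ \mathsf a\ }W\oplus W\oplus U\xrightarrow{\ \mathsf b\ }W,\qquad
\mathsf a=\begin{pmatrix}z_1-B_1\\ z_2-B_2\\ J\end{pmatrix},\quad
\mathsf b=(B_2-z_2,\ z_1-B_1,\ I).
\]
We have $\mathsf b\mathsf a=[B_1,B_2]+IJ$. We call $x$ a \emph{regular datum} if this vanishes and, at every point, $\mathsf a$ is injective and $\mathsf b$ is surjective. Then $E_x=\ker\mathsf b/\operatorname{im}\mathsf a$ is a holomorphic bundle.

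Our matrices $B_1,B_2$ will always be strictly upper triangular. So $T=|z|^2-\bar z_1B_1-\bar z_2B_2$ is invertible for $z\neq0$, and the maps
\begin{gather*}
\iota_x u=(\bar z_2T^{-1}Iu,\,-\bar z_1T^{-1}Iu,\,u),\\
\pi_x(w_1,w_2,u)=u-JT^{-1}(\bar z_1w_1+\bar z_2w_2)
\end{gather*}
induce inverse smooth isomorphisms between $U$ and $E_x$ over $\C^2\setminus0$. In this trivialization the holomorphic structure is $\pi_x\db\iota_x=\db+\beta_x$, where
\begin{equation}\label{betax}
\beta_x=JT^{-2}I\,(\bar z_2d\bar z_1-\bar z_1d\bar z_2).
\end{equation}
This is a finite sum of words $JB\cdots BI$ of length $j\ge2$, multiplied by forms with coefficients homogeneous of degree $-j-1$. The first term is $JI\kappa$, where $\kappa=r^{-4}(\bar z_2d\bar z_1-\bar z_1d\bar z_2)$. The Euclidean trace of $\partial\kappa$ vanishes on $\C^2\setminus 0$.

For metrics $h_U,h_W$ put
\[
\rho_U=JJ^*-I^*I,\qquad \rho_W=[B_1,B_1^*]+[B_2,B_2^*]+II^*-J^*J .
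\]
We use the following classical facts (\cite{ADHM,Do84}, \cite[Chapter 3]{DK}). If $x$ is regular, then for each $h_U$ the function $h_W\mapsto|x|^2$ is proper and strictly convex. Its minimum is the unique solution of $\rho_W=0$, and depends smoothly on $h_U$. With this $h_W$, the induced metric $\II(h_U)$ on $E_x$ has anti-self-dual curvature $F$. Moreover $F$ and $\nabla F$ are $O(r^{-4})$ at infinity, and $\int|F|^2$ is a universal multiple of $\dim W$.

\begin{lem}\label{inst}
Let $x$ be a regular datum as above.

$(1)$ If $h_U'\le Ah_U$, then $\II(h'_U)\le A\,\II(h_U)$.

$(2)$ $\int_{\C^2}|F|\,|z-y|^{-2}\le C$ for all $y$ and $h_U$.

$(3)$ Let $h_W$ be any metric, and suppose that $|x|\le A\ve$ with respect to $h_U,h_W$. On $\{r\ge\ve\}$ the metrics $\II(h_U)$ and $h_U$ are uniformly equivalent, and
\[
h_U^{-1}\II(h_U)=1-r^{-2}\rho_U+O_*\big(\ve^3r^{-3}+|\rho_W|r^{-2}\big).
\]
The constants depend only on $A$ and the dimensions.
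\end{lem}

\begin{proof}
(3) Suppose first that $\rho_W=0$. The maps $\iota_x,\pi_x$ are bounded for $r\ge\ve$, which gives the equivalence. The expression
\[
h_U^{-1}\II(h_U)=\iota_x^*\big(1-\mathsf a(\mathsf a^*\mathsf a)^{-1}\mathsf a^*\big)\iota_x
\]
is smooth in $(x,z)$ wherever $T$ is invertible, and is unchanged when $x$ and $z$ are rescaled together. At $r=1$ we have $\iota_x^*\iota_x=1+I^*I+O(|x|^3)$, $\mathsf a^*\iota_x=J^*+O(|x|^2)$ and $\mathsf a^*\mathsf a=1+O(|x|)$. The expansion follows.

In general, run the gradient flow $h_W^{-1}\dot h_W=-\rho_W$. It decreases $|x|$ and converges to the solution of $\rho_W=0$. So it suffices to show that $\rho_U$ changes by at most $C|\rho_W|$ in total. In a moving unitary frame we have $\dot B_k=-\frac12[\rho_W,B_k]$, $\dot I=-\frac12\rho_WI$ and $\dot J=\frac12J\rho_W$. With $S=II^*+J^*J$, this gives
\begin{gather*}
\dot\rho_U=J\rho_WJ^*+I^*\rho_WI,\\
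-2\dot\rho_W=S\rho_W+\rho_WS+\sum_k\big([[\rho_W,B_k],B_k^*]+[B_k,[B_k^*,\rho_W]]\big).
\end{gather*}
Let $\varphi(y)=\sqrt{y^2+\epsilon}$. Since $\varphi'$ is increasing, diagonalizing $\rho_W$ shows that both double commutators pair nonnegatively with $\varphi'(\rho_W)$. Hence $\frac d{dt}\tr\varphi(\rho_W)\le-\tr(\rho_W\varphi'(\rho_W)S)$. Integrating and letting $\epsilon\to0$, we get
\[
\int_0^\infty\tr\Big(\sqrt{\rho_W^2}\,S\Big)dt\le\tr\sqrt{\rho_W^2}\,\Big|_{t=0}.
\]
The integrand bounds the trace norm of $\dot\rho_U$, as required.

(1) The logarithm of the largest eigenvalue of $\II(h_U)^{-1}\II(h_U')$ is subharmonic on $\C^2$. By (3), its limit at infinity is at most $\log A$.

(2) Use the Weitzenb\"ock inequality $\frac12\Delta|F|^2\ge|\nabla F|^2-C|F|^3$ and the refined Kato inequality $|\nabla F|^2\ge\frac32|d|F||^2$ for anti-self-dual curvature (\cite{Ra,CGH}). The function $v=(|F|^2+\epsilon)^{1/2}$ then satisfies $\Delta v\ge2|d\sqrt v|^2-C|F|^2$. Integration gives $\int|d\sqrt v|^2\le C$. Apply Hardy's inequality to $\sqrt v-\epsilon^{1/4}$ and let $\epsilon\to0$.
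\end{proof}

\subsection{The quiver of a bundle}
The space $V_+$ has a basis $e_1,\dots,e_l$ indexed by the $\mathcal Q_j$. For $p\in\Sigma$, let $W_p$ have a basis indexed by the composition factors at $p$ of all the sheaves $\mathcal Q_j^{**}/\mathcal Q_j$. Order the resulting basis of $V=V_+\oplus\bigoplus W_p$ by placing the factors of $\mathcal Q_j^{**}/\mathcal Q_j$ between $e_{j-1}$ and $e_j$. Give these factors, and $e_j$, the slope of $\mathcal Q_j$. Let $\fn_k$ denote the block matrices, with entries of any kind, that lower the position in this order by at least $k$. Those in $\fn_1$ are called strictly triangular. They never lower the slope.

Fix cut-off functions $\chi_p$, supported in the coordinate balls and equal to $1$ near $p$. Fix also $\db$-closed forms $\eta_\alpha$ which vanish near $\Sigma$ and represent bases of the spaces $H^1(M,\Hom(Q_i,Q_{i'}))$. Given matrices $a_\alpha\in\Hom(V_i,V_{i'})$ and data $x_p$ on $(U_p,W_p)$, the \emph{arrows} are the $a_\alpha$, the matrices $B_1,B_2$ of each $x_p$, and the components $V_i\to W_p$ and $W_p\to V_i$ of $I$ and $J$ in the chosen frames. Let $\fm\subset\End V$ be the algebra without unit generated by the arrows.

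\begin{prop}\label{normal}
There are strictly triangular matrices $a_\alpha$, strictly triangular regular data $x_p$, and a smooth splitting of the filtration over $M\setminus\Sigma$ in which $\db_E=\db+\beta$, with
\begin{equation}\label{nf}
\beta=\sum_p\chi_p\beta_{x_p}+a+c,\qquad a=\sum_\alpha\eta_\alpha\otimes a_\alpha .
\end{equation}
Here $c$ is smooth, vanishes near $\Sigma$, and has coefficients in $\fm^2$.
\end{prop}

By Hartogs' theorem, the splitting identifies $E$ with $E_{x_p}$ near $p$. The classes $a_{ii}$ of Theorem \ref{thmC} are the diagonal blocks of $[a]$.

\begin{proof}
\emph{Step 1: a local normalization.} Fix $p\in\Sigma$. Let $\mathcal S$ be the graded free $\OO_p$-module on which $d_x$ acts, placed in degrees $-1,0,1$. For $x=0$, the complex $(\mathcal S,d_0)$ is the sum of $\OO_p\otimes U_p$ and Koszul resolutions of $\C[-1]$. We claim the following.

\smallskip
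\noindent$(\dagger)$ \emph{If $d$ is a differential on $\mathcal S$ and $d\equiv d_x$ mod $\fn_k$, for some $k\ge1$ and some strictly triangular quadruple $x$, then $\gamma d\gamma^{-1}=d_{x'}$ with $\gamma\equiv1$ and $x'\equiv x$ mod $\fn_k$.}
\smallskip

Let $y$ be the part of $d-d_x$ on the $k$-th diagonal. Then $d_x^2+[d_0,y]\equiv0$ mod $\fn_{k+1}$. The first term is constant and the second vanishes at $z=0$, so $[d_0,y]=0$. Over $\OO_p$ we have $\Ext^1(\OO_p,\OO_p)=0$ and
\[
\Ext^1(\C,\C)=\C^2,\qquad \Ext^1(\OO_p,\C[-1])=\C,\qquad \Ext^1(\C[-1],\OO_p)=\C .
\]
These three groups are represented by the entries of $(B_1,B_2)$, $I$ and $J$ respectively. Hence $y=(d_{x''}-d_0)+[d_0,v]$, with $x''$ and $v$ on the $k$-th diagonal. Conjugation by $1+v$ makes $d\equiv d_{x+x''}$ mod $\fn_{k+1}$. Finitely many repetitions prove $(\dagger)$.

By the horseshoe lemma, the stalk of $\mathcal Q_j^{**}/\mathcal Q_j$ has a triangular resolution made of Koszul complexes. The sheaf $\mathcal Q_j$ is the shifted cone of $\mathcal Q_j^{**}\to\mathcal Q_j^{**}/\mathcal Q_j$, and $E_j$ is an extension of $\mathcal Q_j$ by $E_{j-1}$. Represent all these morphisms by chain maps of free complexes. We obtain a differential $d\equiv d_0$ mod $\fn_1$ on $\mathcal S$ whose only cohomology is the filtered stalk of $E$, in degree $0$. By $(\dagger)$ we may take $d=d_{x_p}$. The datum $x_p$ is regular at $0$ because $E$ is locally free, and elsewhere because $B_1,B_2$ are nilpotent. The map $\pi_{x_p}$ is a splitting of the filtration near $p$. A partition of unity extends these splittings to $M\setminus\Sigma$. So we may assume that $\beta^\circ=\beta-\sum\chi_p\beta_{x_p}$ vanishes near $\Sigma$.

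\emph{Step 2: a global normalization.} Write the space of smooth $\Hom(Q_i,Q_{i'})$-valued $(0,1)$-forms vanishing near $\Sigma$ as $\mathcal B\oplus\mathcal H\oplus\mathcal C$. Here $\mathcal B$ consists of those which are $\db$-exact on $M$, $\mathcal H$ is spanned by the $\eta_\alpha$, and $\mathcal C$ is any linear complement. Suppose that the $\mathcal B$-component of $\beta^\circ$ lies in $\fn_k$. Its part on the $k$-th diagonal is $\db u$, where $u$ lies on that diagonal and is holomorphic near $\Sigma$.

Let $g=1+u$ act on the summand $\OO_p\otimes U_p$ of $\mathcal S$. Then $gd_{x_p}g^{-1}\equiv d_{x_p}$ mod $\fn_{k+1}$. By $(\dagger)$ we get a chain isomorphism $\gamma g$ from $d_{x_p}$ to some $d_{x_p'}$, with $\gamma\equiv1$ and $x_p'\equiv x_p$ mod $\fn_{k+1}$. On a punctured ball it induces the gauge transformation $g_p=\pi_{x_p'}\gamma g\iota_{x_p}$. This takes $\beta_{x_p}$ to $\beta_{x_p'}$, and $g_p\equiv g$ mod $\fn_{k+1}$. Patch the $g_p$ with $g$ by cut-off functions, and change the splitting accordingly. The new $\beta^\circ$ vanishes near $\Sigma$ and is congruent to $\beta^\circ-\db u$ mod $\fn_{k+1}$. After finitely many steps we reach \eqref{nf}, with $c$ of type $\mathcal C$.

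Let $\tilde\fm$ be generated by the arrows and the coefficients of $c$. Integrability gives $\db c=-\sum\db(\chi_p\beta_{x_p})-\beta\wedge\beta$, which has coefficients in $\tilde\fm^2$. Since $\db$ is injective on $\mathcal C$, so does $c$. Thus $\tilde\fm=\fm+\tilde\fm^2$. As $\tilde\fm$ is nilpotent, $\tilde\fm=\fm$.
\end{proof}

\section{Quiver flows with drift}

In this section a \emph{system} consists of a finite-dimensional graded space $V=\bigoplus V_i$, masses $m_i\ge0$, finitely many arrows $x_\alpha:V_i\to V_{i'}$, and a drift $\tau$. Write $V=V_+\oplus V_0$ according to whether the mass is positive or zero, with projections $\pi_+,\pi_0$. The drift is a graded endomorphism of $V_+$, extended by zero. Metrics, subspaces and filtrations are understood to respect the grading, and $m$ is the endomorphism $\bigoplus m_i$. For a path of metrics $h$, put
\begin{equation}
\Phi(h)=m(\tau+\tau^*)+[x,x^*],\qquad \DD(h)=m\,h^{-1}\dot h+\Phi(h).
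\end{equation}
Adjoints are taken with respect to $h$, and expressions such as $[x,x^*]$ are summed over $\alpha$. We call $\DD(h)$ the \emph{defect}. If $h=k[g]$ for a path $g$ of graded automorphisms, then differentiation shows that
\begin{equation}\label{change}
\begin{gathered}
g\DD(h)g^{-1}\ \text{ is the defect of }k\text{ for the arrows }gx_\alpha g^{-1}\\
\text{and the drift }(g\tau g^{-1}+\dot gg^{-1})|_{V_+}.
\end{gathered}
\end{equation}

Let $\fm$ be the algebra without unit generated by the arrows, and let $\fa_j=\pi_+\fm^j\pi_+$. The system is \emph{nilpotent} if $\fm$ is nilpotent and $\tau\in\fm$. A filtration of $V_+$ is \emph{admissible} if it satisfies \eqref{gap} with $\tau$ in place of $N$. By the Leibniz rule, this notion is unchanged when a graded element of $\fa_2$ is added to $\tau$.

\begin{thm}\label{finite}
A nilpotent system has a unique admissible filtration $F$ of least norm. There is a smooth path of metrics $h(t)$, defined for large $t$, such that:

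$(a)$ $\int^\infty|\DD(h)|_h\,dt<\infty$;

$(b)$ $|x|_h\le Ct^{-1/2}$, $|h^{-1}\dot h|_h\le Ct^{-1/4}$, and $t^{-C}\le h\le t^C$ relative to a fixed metric;

$(c)$ $h|_{V_+}\asymp D(t)[e^{-tN}]$ for every graded $N\in\tau+\fa_2$. Here $D$ is monomial, of depth at most $\max(\dim V_+-1,0)$, and its exponents of $t$ define $F$.
\end{thm}

\subsection{The rescaled limit}
Since $\ad_\tau^k\fa_j\subset\fm^{j+k}$, the filtration with $F_{-2d}=V_+\cap\fm^dV$ is admissible. Consider a basis $(e_b)$ of $V_+$ with weights $\lambda_b$. The filtration it defines is admissible exactly when
\begin{equation}\label{entries}
\lambda_a\le\lambda_b-j-2k\quad\text{whenever }(\ad_\tau^kw)_{ab}\ne0\text{ for a word }w\in\fa_j\text{ of length }j .
\end{equation}
Using bases orthonormal for a fixed metric, we see by compactness that a minimizer exists. Any two filtrations are split by a common basis, and in that basis \eqref{entries} is a convex condition. Hence the minimizer $F$ is unique. Fix a basis that splits $F$, and define $\xi e_b=\frac12\lambda_be_b$.

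For a system whose drift $\xi$ is diagonalizable with real eigenvalues, a \emph{subobject} is a subspace $S$ invariant under $\xi$ and the arrows. Its degree is $\deg S=\tr(m\xi|_S)$. Such a system is \emph{semistable} if $\deg V=0$ and all subobjects have degree at most $0$. It is \emph{stable} if moreover $V\ne0$ and all nonzero proper subobjects have negative degree.

\begin{lem}\label{limit}
There is a smooth path $g(t)$ of graded automorphisms of $V$, equal to $t^\xi e^{-t\tau}$ on $V_+$, such that $g^{\pm1}$ grow at most polynomially, $\dot gg^{-1}=O(t^{-1/2})$, and
\begin{equation}\label{conv}
t^{1/2}gx_\alpha g^{-1}=y_\alpha+O(t^{-c})
\end{equation}
for some arrows $y_\alpha$ and some $c>0$. The system $(V,m,y,\xi)$ is semistable. If $\xi=0$, one can arrange that $y=0$.
\end{lem}

\begin{proof}
To $v\in V\otimes\C(t)$ associate the vector
\begin{equation}\label{embed}
\big(t^{|w|/2}\,t^\xi e^{-t\tau}\pi_+wv,\ \ t^{|w|/2-A}\,\pi_0wv\big)_w ,
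\end{equation}
where $w$ runs over the finitely many nonzero words in the arrows, including the empty word. Each coordinate is a rational function times a real power of $t$. Let $\ord v$ be the largest growth exponent among these coordinates. Clearly
\begin{equation}\label{ordx}
\ord(x_\alpha v)\le\ord v-\tfrac12 .
\end{equation}
Condition \eqref{entries} says that $t^{j/2}t^\xi e^{-t\tau}we^{t\tau}t^{-\xi}$ is bounded for $w\in\fa_j$. So, if $A$ is large, $\ord v$ is the growth exponent of $t^\xi e^{-t\tau}v$ for all $v\in V_+\otimes\C(t)$. Next,
\[
e^{-t\tau}\pi_+w\dot v=\partial_t(e^{-t\tau}\pi_+wv)+\tau e^{-t\tau}\pi_+wv .
\]
Differentiation lowers the degree of a rational function, and $t^\xi\tau t^{-\xi}=O(t^{-1/2})$ because $\tau\in\fa_1$. Hence
\begin{equation}\label{ordd}
\ord\dot v\le\ord v-\tfrac12 .
\end{equation}

For each massless $V_i$, choose $\dim V_i$ of the coordinates in \eqref{embed} whose determinant on $V_i$ has the largest growth exponent. Let $g(t):V_i\to V_i$ be given by these coordinates, in a fixed basis. By Cramer's rule they dominate all the other coordinates. Thus, for every $i$ and every $v\in V_i\otimes\C(t)$, the growth exponent of $gv$ is $\ord v$. The columns of $g^{-1}$ are rational vectors times powers of $t$. Applying \eqref{ordx} and \eqref{ordd} to them shows that $t^{1/2}gx_\alpha g^{-1}$ and $t^{1/2}g\,\partial_t(g^{-1})$ are bounded. A bounded function of the form $f(t)t^a$, with $f$ rational, converges at a polynomial rate. This gives \eqref{conv}.

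Let $S$ be a subobject of $(V,m,y,\xi)$. We may choose the eigenbasis $(e_b)$ of $\xi$ so that part of it spans $S\cap V_+$. Suppose that equality holds in \eqref{entries} for some $w,k,a,b$. By \eqref{conv}, the same word in the arrows $y$ has the entry
\[
w(y)_{ab}=\frac{(-1)^k}{k!}(\ad^k_\tau w)_{ab}\neq0 .
\]
Therefore $e_b\in S$ implies $e_a\in S$. It follows that lowering the weights on $S\cap V_+$ by a small amount preserves \eqref{entries}. Minimality of $F$ then gives $\deg S\le0$. All the weights can be shifted together in either direction, so $\deg V=0$.

If $\xi=0$, then $\fa_1=0$ and $\tau=0$. The construction then works with $t^{|w|}$ in place of $t^{|w|/2}$ in \eqref{embed}, and gives $y=0$.
\end{proof}

\subsection{Stable and semistable systems}

\begin{lem}\label{stable}
A stable system $(V,m,y,\xi)$ has a metric $k$ with $\Phi(k)=0$.
\end{lem}

\begin{proof}
Fix a background metric. For graded, self-adjoint, trace-free $\sigma$, put $\tilde y=e^{\sigma/2}ye^{-\sigma/2}$, $\tilde\xi=e^{\sigma/2}\xi e^{-\sigma/2}$ and
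\[
X(\sigma)=m(\tilde\xi+\tilde\xi^*)+[\tilde y,\tilde y^*].
\]
This is again graded, self-adjoint and trace-free, and we need a zero of $X$. Suppose there is none. Brouwer's theorem, applied to $-RX/|X|$, gives for each $R\geq1$ some $\sigma$ with $|\sigma|=R$ and $X(\sigma)=-\epsilon\sigma$, where $\epsilon>0$. Pair this equation with $\sigma$. In an eigenbasis of $\sigma$,
\[
\epsilon R^2+2\real\tr(m\xi\sigma)+\sum|y_{ab}|^2(\sigma_a-\sigma_b)e^{\sigma_a-\sigma_b}=0 .
\]
Since $de^d\ge e^d-1$, we obtain
\begin{equation}\label{pair}
\epsilon R^2+|\tilde y|^2+2\real\tr(m\xi\sigma)\le|y|^2 .
\end{equation}
Hence $\epsilon R\le C$ and $|\tilde y|^2\le CR$. The equation $X=-\epsilon\sigma$ now gives $|\tilde\xi+\tilde\xi^*|\le CR$. As $|\tilde\xi+\tilde\xi^*|^2=2|\tilde\xi|^2+2\tr\xi^2$, we also have $|\tilde\xi|\le CR$.

Let $R\to\infty$ along a sequence for which the eigenbases converge and $\sigma/R\to u$. Then $u$ is nonzero and trace-free. The bounds on $\tilde y$ and $\tilde\xi$ force $y_{ab}=\xi_{ab}=0$ whenever $u_a>u_b$. So the span $S_s$ of the eigenvectors of $u$ with eigenvalue at most $s$ is a subobject. Stability gives
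\[
\tr(m\xi u)=-\int_{\min u}^{\max u}\deg S_s\,ds>0 .
\]
This contradicts \eqref{pair}.
\end{proof}

\begin{lem}\label{reduce}
Let $(V,m,y,\xi)$ be semistable with $\xi\ne0$. Assume Theorem \ref{finite} for all nilpotent systems $V'$ with $\dim V'_+<\dim V_+$. Then there is a path $k(s)$ with integrable defect such that
\[
|y|_k+|\xi|_k+|k^{-1}\dot k|_k\le C,\qquad s^{-C}\le k\le s^C,
\]
and $k|_{V_+}$ is equivalent to a monomial metric of depth at most $\dim V_+-2$.
\end{lem}

\begin{proof}
\emph{Step 1: the linearization.} A maximal chain of subobjects of degree $0$ has stable quotients. By additivity of the degree, a nonzero morphism between stable systems is an isomorphism. After splitting the chain we may therefore write
\[
V=\bigoplus_jS_j\otimes V_j',\qquad y=y_0+y',\qquad \xi=\xi_0+\xi' .
\]
Here the $S_j$ are stable and pairwise non-isomorphic, $y_0$ and $\xi_0$ act on the $S_j$, and $y'$ and $\xi'$ are strictly triangular. Give $S_j$ the metric $k_j$ of Lemma \ref{stable}. On graded endomorphisms of $V$ define
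\[
\PP u=m[u,\xi_0]+[[u,y_0],y_0^*]=m[\xi_0^*,u]+[y_0,[y_0^*,u]] .
\]
The two expressions agree, as one sees by commuting $u$ with the identity $m(\xi_0+\xi_0^*)+[y_0,y_0^*]=0$. In particular $(\PP u)^*=\PP(u^*)$. Pair both expressions with $u$ and add. The drift terms contribute a purely imaginary number, so
\[
2\real\tr(u^*\PP u)=|[u,y_0]|^2+|[u,y_0^*]|^2 .
\]
Thus an element of $\ker\PP$ commutes with $y_0$, and then also with $\xi_0$. Hence $\ker\PP=\fg':=\bigoplus\End V_j'$. The image of $\PP$ lies in the annihilator $\fg'^\perp$ of $\fg'$ for the trace pairing. By counting dimensions, $\PP$ is bijective on $\fg'^\perp$. Note that $\PP$ acts only on the factors $S_j$.

\emph{Step 2: the new system.} Put $m_j'=\tr(m|_{S_j})$. Let $\hat m$ be $m$ on the summands with $m_j'>0$, and $1$ on the others. The graded endomorphisms of $V$ are the direct sum of $\hat m\fg'$ and $\fg'^\perp$. Consider
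\[
\ell=m\xi'+[y',y_0^*].
\]
If $u$ lies on one diagonal above the main one, conjugating $(y,\xi)$ by $1+u$ changes $\ell$ by $\PP u$ plus terms on higher diagonals. After successive conjugations we may assume that $\ell=\hat m\tau'$ with $\tau'\in\fg'$. Write $\tr_j$ for the partial trace over $S_j$ of the block in $\End(S_j\otimes V_j')$. Then $\tr_j\ell=\tr_j(m\xi')$. This vanishes if $m_j'=0$. So $\tau'$ vanishes on those summands, and $\ell=m\tau'$.

Let the arrows $x'$ on $V'=\bigoplus V'_j$ be the coefficients of the $y'_\alpha$ in orthonormal bases of the spaces $\Hom(S_j,S_{j'})$. They generate a nilpotent algebra $\fm'$. Let $\tilde\fm$ be generated by $\fm'$ and the coefficients of $\xi'$. The minimal polynomial $f$ of $\xi$ has simple roots, and $f(\xi_0)=0$. Expand $f(\xi_0+\xi')=0$, multiply by $mf'(\xi_0)^{-1}$, and apply $\tr_j$. This gives
\[
m_j'\tau_j'=\tr_j(m\xi')\in\tilde\fm^2 .
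\]
Since $m\xi'=m\tau'-[y',y_0^*]$, we get $\tilde\fm=\fm'+\tilde\fm^2$, and so $\tilde\fm=\fm'$. Therefore $(V',m',x',\tau')$ is a nilpotent system, $\tau'\in\fm'^2$, and $\xi'$ has coefficients in $\fm'$.

As $\xi\neq0$, some $S_j$ has nonzero drift. Its degree is zero, so its part of positive mass has dimension at least two. Hence $\dim V_+'<\dim V_+$.

\emph{Step 3: the path.} Let $h'(s)$ be given by Theorem \ref{finite} for $V'$, and put $k_1=\bigoplus k_j\otimes h_j'$. In this metric $|y'|+|\xi'|\le Cs^{-1/2}$, and
\[
\DD(k_1)=m(h'^{-1}\dot h'+\tau'+\tau'^*)+[y',y'^*].
\]
Decompose $[y',y'^*]=\hat m\phi-\PP\sigma$, with $\phi\in\fg'$ and $\sigma\in\fg'^\perp$. Then $\DD(k_1)+\PP\sigma$ lies in $\hat m\fg'$, and its partial traces are the components of $\DD(h')$. So its norm is at most $C|\DD(h')|$. The endomorphism $\sigma$ is self-adjoint and quadratic in $x',x'^*$. By $(b)$, we have $|\sigma|\le Cs^{-1}$ and $|\dot\sigma|\le Cs^{-5/4}$.

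Set $k=k_1(1+\sigma)$. Adjoints for $k$ are obtained from those for $k_1$ by conjugating with $1+\sigma$. The second formula for $\PP$ therefore gives
\[
\DD(k)=\DD(k_1)+\PP\sigma+O(s^{-5/4}),
\]
which is integrable. The stated bounds follow from $(b)$ for $h'$. The last assertion follows from $(c)$ for $h'$, where $N=0$ is allowed because $\tau'\in\fm'^2$.
\end{proof}

\subsection{A proof of Theorem \ref{finite}}
We use induction on $\dim V_+$. Take $g$ and $y$ from Lemma \ref{limit}. If $\xi=0$, take $y=0$ and let $k$ be constant. Otherwise take $k$ from Lemma \ref{reduce}. Put
\[
h(t)=k(\log t)[g(t)] .
\]
On $V_+$ we have $g\tau g^{-1}+\dot gg^{-1}=\xi/t$. By \eqref{change}, \eqref{conv} and the polynomial bounds on $k$,
\[
|\DD(h)|_h\le t^{-1}|\DD(k)|_k(\log t)+Ct^{-1-c}(\log t)^C .
\]
This proves $(a)$. In the same way $|x|_h\le Ct^{-1/2}$ and $|h^{-1}\dot h|_h\le Ct^{-1/2}(\log t)^C$, which proves $(b)$.

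The spectral projections of $\xi$ are polynomials in $\xi$, so they are bounded in the metric $k$. Hence $k|_{V_+}$ is equivalent to the sum of its restrictions to the eigenspaces of $\xi$. The restriction of a monomial metric to a fixed subspace is equivalent to a monomial metric: order the basis by growth, and choose a basis of the subspace in echelon form. Thus $k(\log t)[t^\xi]$ is equivalent on $V_+$ to a monomial metric $D(t)$ whose exponents of $t$ define $F$. This proves $(c)$ for $N=\tau$.

Finally let $N=\tau+w$ with $w\in\fa_2$. By $(b)$, $|e^{-t\tau}we^{t\tau}|_{D(t)}\le C/t$. The entries of $e^{-u\tau}we^{u\tau}$ are polynomials in $u$, and $D(t)$ is diagonal. So $|e^{-u\tau}we^{u\tau}|_{D(t)}\le C/t$ for all $0\le u\le t$. The matrix $Z(u)=e^{-u\tau}e^{uN}$ solves $Z'=(e^{-u\tau}we^{u\tau})Z$. By Gronwall's inequality, $Z(t)^{\pm1}$ are bounded in the metric $D(t)$. Hence $D(t)[e^{-t\tau}]\asymp D(t)[e^{-tN}]$. \qed

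\section{Proofs of Theorem \ref{thmA}, Corollary \ref{corB} and Theorem \ref{thmC}}

We use the splitting of Proposition \ref{normal} and construct a family $\tilde H(t)$ to which Lemma \ref{compare} applies. Throughout, $t$ is large and
\[
\ve=t^{-1/2},\qquad R=\ve^{3/4}.
\]

\subsection{The reduced system}
For each $\eta_\alpha$ joining two bundles of equal slope, put $u_\alpha=-\GG L\eta_\alpha$ and $\eta_\alpha'=\eta_\alpha-\db u_\alpha$. Then $L\eta'_\alpha=\Pi L\eta_\alpha$. A linear change of the $\eta_\alpha$ affects neither $a$ nor $\fm$, so we may assume that the $\eta_\alpha'$ are orthonormal in $L^2(\nu)$. Let $g=1+\sum u_\alpha\otimes a_\alpha$. By \eqref{betax} and \eqref{nf},
\[
\tilde\beta:=g\beta g^{-1}-\db g\,g^{-1}=\beta_1+\beta_2+\beta_3,
\]
where the three terms are as follows.
\begin{itemize}
\item $\beta_1=\sum\eta'_\alpha\otimes a_\alpha$. Thus $L\beta_1=N$, the endomorphism in Theorem \ref{thmC}.
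\item $\beta_2$ has values in $\End^0G$ and coefficients in $\fm^2$. It is a smooth form plus the slope-preserving part of $\sum\chi_pJI\kappa$.
\item $\beta_3$ is a finite sum of terms $\varphi\otimes w$. Either $w\in\fm^j$ with $j\ge3$ and $\varphi=O_*(r^{-j-1})$, or $w$ strictly raises the slope and $\varphi=O_*(r^{-C})$.
\end{itemize}
Since $\omega$ is Euclidean up to $O(r)$ and $\partial\kappa$ has zero Euclidean trace, $L\beta_2=O_*(r^{-3})$ on $M\setminus\Sigma$. This is integrable, and we define
\[
\tau=N+\Pi L\beta_2\in N+\fa_2 .
\]

Give $V_i$ the mass $m_i$ and $W_p$ the mass $0$. Multiply the arrows coming from $x_p$ by $\sqrt{c_p}$, with $c_p$ as in \eqref{green}. Keep only the slope-preserving part of each arrow, and call the resulting arrows $x$. Then $(V,m,x,\tau)$ is a direct sum of nilpotent systems, one for each slope $\mu$. Since the original arrows never lower the slope, its spaces $\fa_j$ are those of the introduction.

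Apply Theorem \ref{finite} to each summand, multiply the resulting path by $e^{-\mu t}$, and let $h(t)$ be the direct sum. Let $\DD(t)$ be the sum of the defects. Then $|\DD|$ is integrable, $K_h\asymp K(t)$, and
\begin{equation}\label{ode}
m(h^{-1}\dot h+\theta_0+\tau+\tau^*)+[x,x^*]=\DD\qquad\text{on }V_+ .
\end{equation}
From now on norms and adjoints are taken with respect to $h(t)$. A fixed matrix that strictly raises the slope has exponentially small norm. Hence each fixed $w\in\fm^j$ satisfies $|w|\le C\ve^j$. For $r\ge\ve$ we obtain
\begin{equation}\label{sizes}
\begin{gathered}
|\nabla^k(g-1)|+|\nabla^k\beta_1|\le C_k\ve,\\
\beta_2,\ L\beta_2=O_*(\ve^2r^{-3}),\qquad \beta_3=O_*(\ve^3r^{-4}).
\end{gathered}
\end{equation}
Let $\rho_p\in\End^0G|_p$ be $JJ^*-I^*I$ computed from the slope-preserving part of $x_p$. The full datum $x_p$ then satisfies
\begin{equation}\label{rho}
|\rho_U-\rho_p|\le C\ve^3,\qquad |\rho_W|\le C\min(\ve^2,|\DD|+\ve^3).
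\end{equation}

\subsection{The metric away from $\Sigma$}
The mean curvature of $K_h$ for the holomorphic structure $\db+\tilde\beta$ is
\[
\theta_0+L\tilde\beta+(L\tilde\beta)^*+\sum_k[\tilde\beta_{\bar k},\tilde\beta_{\bar k}^*],
\]
with components taken in a unitary coframe. By \eqref{sizes}, for $r\geq\ve$ this equals $\theta_0+N+N^*+q+O(\ve^3r^{-5})$, where
\[
q=L\beta_2+(L\beta_2)^*+\sum_k[\beta_{1,\bar k},\beta_{1,\bar k}^*].
\]
Put
\[
\hat q=q+\sum_pc_p\rho_p\delta_p,\qquad s=-\GG\hat q .
\]
By the normalization of the arrows,
\begin{equation}\label{proj}
N+N^*+\Pi\hat q=\tau+\tau^*+m^{-1}[x,x^*]|_{V_+}.
\end{equation}
The section $s$ is self-adjoint and commutes with $\theta_0$. Away from $\Sigma$ it satisfies $Ps=\Pi\hat q-q$. By \eqref{green},
\begin{equation}\label{s}
s=O_*(\ve^2r^{-2}),\qquad s=-r^{-2}\rho_p+O_*(\ve^2r^{-1})\ \text{ near }p .
\end{equation}
It depends on $t$ only through the adjoints of fixed slope-preserving matrices $w$. By Theorem \ref{finite}$(b)$, $\partial_tw^*=[w^*,h^{-1}\dot h]=O(\ve^{1/2}|w|)$. Hence $|\partial_ts|\le C\ve^{5/2}r^{-2}$.

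On $\{r\ge R\}$ the section $s$ is small, and we define
\[
H_{\rm out}=\big(K_h(1+s)\big)[g] .
\]
Replacing $K_h$ by $K_h(1+s)$ adds $\sqrt{-1}\Lambda_\omega\db_{\tilde\beta}((1+s)^{-1}\partial_{\tilde\beta}s)$ to the mean curvature. By \eqref{sizes} and \eqref{s}, this term differs from $Ps$ by at most
\[
C\big(|\tilde\beta||\nabla s|+(|\nabla\tilde\beta|+|\tilde\beta|^2)|s|+|\nabla s|^2+|s||\nabla^2s|\big)\le C\ve^3r^{-5}.
\]
Using \eqref{proj}, we get
\begin{align*}
g\,\theta_{H_{\rm out}}\,g^{-1}&=\theta_0+\tau+\tau^*+m^{-1}[x,x^*]|_{V_+}+O(\ve^3r^{-5}),\\
g\,(H_{\rm out}^{-1}\partial_tH_{\rm out})\,g^{-1}&=h^{-1}\dot h+O(\ve^{5/2}r^{-2}).
\end{align*}
Together with \eqref{ode}, these give
\begin{equation}\label{outer}
\begin{aligned}
&|H_{\rm out}^{-1}\partial_tH_{\rm out}+\theta_{H_{\rm out}}|\le C(|\DD|+\ve^3r^{-5}+\ve^{5/2}r^{-2}),\\
&|\theta_{H_{\rm out}}|\le C(1+\ve^3r^{-5}).
\end{aligned}
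\end{equation}
If $\Sigma=\emptyset$, then $r=1$, and Lemma \ref{compare} applies to $\tilde H=H_{\rm out}$.

\subsection{Gluing in the instantons}
Now let $n=2$. Near $p\in\Sigma$ we have $E=E_{x_p}$, with the metric $\II_p=\II(K_h|_p)$. Note that $\ve^3=R^4$. On the annulus $R\le r\le2R$, \eqref{sizes} and \eqref{s} give the first of the following expansions. Lemma \ref{inst}(3) and \eqref{rho} give the second.
\begin{align*}
(K_h|_p)^{-1}H_{\rm out}&=1-r^{-2}\rho_p+O_*(R),\\
(K_h|_p)^{-1}\II_p&=1-r^{-2}\rho_p+O_*(R+|\rho_W|R^{-2}).
\end{align*}
All terms after the leading $1$ tend to zero. Let $\psi$ be a fixed cut-off function of $r/R$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. Define a smooth metric on $E$ by $\tilde H=\psi\,\II_p+(1-\psi)H_{\rm out}$ near each $p$, and by $H_{\rm out}$ elsewhere.

On the annulus, the two expansions and \eqref{outer} give
\begin{equation}\label{neck}
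|\theta_{\tilde H}|\le C(R^{-1}+|\rho_W|R^{-4})\le CR^{-2}.
\end{equation}
On the ball $r\le R$ the curvature $F$ of $\II_p$ has zero Euclidean trace, so
\begin{equation}\label{inner}
|\theta_{\tilde H}|\le CR|F|,\qquad \int_{r\le R}|\theta_{\tilde H}|\,d\nu\le CR^3\|F\|_{L^2}\le CR^3 .
\end{equation}
Since $|h^{-1}\dot h|\le C$, Lemma \ref{inst}(1) bounds $\II_p^{-1}\partial_t\II_p$. Also $\partial_t\psi=O(1/t)$. So $\tilde H^{-1}\partial_t\tilde H$ is bounded on $\{r\le2R\}$, a set of volume $O(R^4)$. Combining this with \eqref{rho}, \eqref{outer}, \eqref{neck} and \eqref{inner}, we find
\[
\int_M|\tilde H^{-1}\partial_t\tilde H+\theta_{\tilde H}|\,d\nu\le C(|\DD|+\ve^3R^{-1}+\ve^{5/2}+R^3)\le C(|\DD|+t^{-9/8}).
\]
This proves \eqref{integrable}. In \eqref{kato}, the region $r\ge2R$ contributes at most $C(1+\ve^3R^{-3})$ by \eqref{outer}. The annuli contribute at most $C$ by \eqref{neck}. The balls contribute at most $CR$ by \eqref{inner} and Lemma \ref{inst}(2). Hence Lemma \ref{compare} applies.

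\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmC}]
In both cases we have shown that $H(t)\asymp\tilde H(t)$ uniformly on $M$. We have $H_{\rm out}\asymp K_h$ for $r\ge R$. By Lemma \ref{inst}(3), $\II_p\asymp K_h$ on the part $r\ge\ve$ of a fixed ball around $p$. So $H\asymp K_h\asymp K(t)$ for $r\ge\ve$, and $H\asymp\II_p$ on that ball. The same holds with $\ve$ replaced by any fixed multiple of it, so $r$ may be replaced by $\dist(\cdot,\Sigma)$. By Lemma \ref{inst}(1), $\II_p\asymp\II(K(t)|_p)$. The assertions about $N$ and $D$ are those of Theorem \ref{finite}, because the minimization problem splits according to the slopes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By \eqref{main} it suffices to treat $D_i(t)[e^{-tN_i}]$. The product of its $k$ largest eigenvalues is comparable to the largest squared modulus of a $k\times k$ minor of $D_i(t)^{1/2}e^{-tN_i}$. Each minor is a monomial times a polynomial in $t$. So this product is equivalent to a monomial, and the same is true of the ratios of consecutive products.
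\end{proof}

\section{Some applications}

\subsection{A proof of Theorem \ref{thmD}(1)}
Choose $\eta$ with $\zeta[\eta]=1$, and let $E'$ be the extension of $\OO$ by $\OO$ with class $[\eta]$. Here $V=\C^2$. The drift is given by $Ne_2=e_1$ and $Ne_1=0$, and $\fa_1=\C N$. The least filtration gives $e_1,e_2$ the weights $-\frac12,\frac12$, and the depth is at most one. By Theorems \ref{thmA} and \ref{thmC},
\begin{equation}\label{ex}
|v_1e_1+v_2e_2|^2_{H(t)}\asymp t^{-1/2}|v_1-tv_2|^2+t^{1/2}|v_2|^2 .
\end{equation}
The determinant is equivalent to $1$ and the trace to $t^{3/2}$, which gives the eigenvalues. In any fixed basis the product of the two diagonal entries is at least $ct$. So $H(t)$ is not equivalent to a diagonal metric.

Finally let $v=te_1+e_2$ and $T=At^{1/2}$. By \eqref{ex}, $|v|^2_{H(t+T)}\ge e\,|v|^2_{H(t)}$ if $A$ is a large constant. Since $\sup_M|\theta_H|$ is nonincreasing, \eqref{flow} gives $T\sup_M|\theta_{H(t)}|\ge1$. \qed

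\subsection{A proof of Theorem \ref{thmD}(2)}
Let $\pi:M\to S$ be the blow-up, with exceptional curve $Z$. Since $\zeta\neq0$, for each $j>0$ there is $A_j\in\Pic^0(S)$ such that $\mathcal L=\OO(jZ)\otimes\pi^*A_j$ has degree zero. For large $j$ the bundle $\pi^*(K_S\otimes A_j)$ has negative degree, so
\[
H^2(M,\mathcal L^{-1})^*=H^0(S,K_S\otimes A_j)=0 .
\]
Also $\chi(\mathcal L^{-1})=\chi(\OO_M)-\frac12j(j+1)<0$, so $H^1(M,\mathcal L^{-1})\ne0$. Let $E'$ be the bundle of part (1) on $M$. A nonzero class in $H^1(M,\mathcal L^{-1})$ lifts to $H^1(M,\mathcal L^{-1}\otimes E')$. It defines an extension
\[
0\to E'\to E\to\mathcal L\to0
\]
in which neither $E'$ nor $E/\OO$ splits. Hence the saturated subsheaves of degree zero form the chain $0\subset\OO\subset E'\subset E$.

Now $V=\langle e_1,e_2\rangle\oplus\langle e_3\rangle$, and $N$ is as in part (1). Elements of $\fm^2$ vanish on the first superdiagonal. So by \eqref{nf}, the first superdiagonal of $a$ represents the two consecutive extension classes. In particular some arrow $w$ sends $e_3$ to a vector with nonzero $e_2$-component, and $\ad_Nw$ sends $e_3$ to a nonzero multiple of $e_1$. Every filtration satisfying \eqref{gap} is therefore split by $e_1,e_2,e_3$, and the conditions on its weights are
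\[
\lambda_2-\lambda_1\ge1,\qquad\lambda_3-\lambda_2\ge1,\qquad\lambda_3-\lambda_1\ge3 .
\]
The solution of least norm is $(-\frac32,0,\frac32)$. By \eqref{main}, the quotient metric on $\mathcal L$ grows like $t^{3/2+o(1)}$. Without the last inequality, which is due to the drift, the solution would be $(-1,0,1)$. \qed

\begin{rem}
Bubbles also change the exponents. Let $\mathcal L$ be a nontrivial line bundle of degree zero on a primary Hopf surface. Then $\mathcal L^{-1}$ has no cohomology, so there is a locally free extension $0\to\OO\to E\to\mathcal L\otimes\mathcal J_p\to0$, where $\mathcal J_p$ is the ideal sheaf of a point. Here $a=0$, $N=0$, and $\fa_1=\fa_2$ is spanned by $JI\neq0$. By Theorem \ref{thmC}, the eigenvalues of $H(0)^{-1}H(t)$ away from $p$ are equivalent to $t^{\pm1}$. The lattice of subsheaves modulo codimension two, proposed for the K\"ahler case in \cite{Lam}, would give $t^{\pm1/2}$.
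\end{rem}

\end{document}
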